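\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\uw}{\underline{w}}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
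\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\title[Categorified Soergel Bimodules]{Categorified Soergel Bimodules and Minimal Categorical Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bott--Samelson resolutions of a Schubert variety share a smallest summand in equivariant cohomology and, locally over the representation ring, in equivariant $K$-theory. For the categorification of $K$-theory Soergel bimodules by coherent sheaves, the corresponding statement is the conjecture of Bondal--Orlov on minimal categorical resolutions of singularities.

We show that this conjecture is false. Every singular Schubert variety has infinitely many equivariant categorical resolutions with the same $K$-theory Soergel bimodule, such that no resolution is contained in all of them. More generally, a projective variety in characteristic zero has a smallest categorical resolution only if it is smooth.

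We also show that crepant resolutions need not be minimal, contrary to a conjecture of Kuznetsov. One counterexample is a finite algebra over the surface $xy=z^4$. Another is an admissible subcategory of the derived category of an ordinary toric resolution.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $0$. Fix a connected reductive group $G$ over $k$ with simply connected derived group, a Borel subgroup $B$ and a maximal torus $T\subset B$. We write $W$ for the Weyl group, $\cB=G/B$ for the flag variety, $X_w\subset\cB$ for the Schubert variety of $w\in W$ and $R=K_0^T(\mathrm{pt})$ for the representation ring of $T$.

\subsection{Indecomposable Soergel bimodules}
A reduced expression $\uw=(s_1,\dots,s_m)$ of $w$ gives the \emph{Bott--Samelson resolution}
$$p:\BS(\uw)=P_{s_1}\times_B\dots\times_BP_{s_m}/B\to X_w.$$
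The resolution depends on the expression, but a part of its cohomology does not. By Soergel's classification \cite{Soe}, the bimodule $H^\bullet_T(\BS(\uw),\Q)$ has a unique indecomposable summand of full support, and this summand depends only on $w$. It is the equivariant intersection cohomology of $X_w$ and occurs in the cohomology of every equivariant resolution. For coefficients of positive characteristic, its role is taken by a parity sheaf, see \cite{JMW}.

\subsection{$K$-theory Soergel bimodules and their categorification}
Eberhardt \cite{Ebe} studies \emph{$K$-theory Soergel bimodules}, the summands of sums of the $R$-bimodules
$$K_0^T(\BS(s_1,\dots,s_m))=R\otimes_{R^{s_1}}\dots\otimes_{R^{s_m}}R.$$
He proposes to categorify them by the categories $\Db(\Coh_B(\BS(s_1,\dots,s_m)))$, with functors given by kernels on derived fibre products over $\cB$. He also raises the question whether indecomposable objects are unique, see \cite[Section 1.6]{Ebe}.

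The theory was extended to Kac--Moody groups by Eberhardt--Eteve \cite{EE}, and the Krull--Schmidt property was recently found to fail for affine $\mathfrak{sl}_2$, see \cite{Mul}. However, Soergel's uniqueness statement does hold after completing $R$ at any prime ideal, see Proposition \ref{prop:local}. So one may hope that it lifts to the categorification, and that the derived categories of all resolutions of $X_w$ share a smallest piece.

\subsection{Categorical resolutions}
This hope is a special case of a conjecture in birational geometry. A \emph{categorical resolution} of a variety $X$ is a smooth dg category $\cC$ with adjoint functors
$$\pi^*:\Perf(X)\to\cC\quad\text{and}\quad\pi_*:\cC\to\Db(X)$$
such that $\pi_*\pi^*\cong\id$, see Definition \ref{def:resolution}. The basic example is the derived category of a resolution of a variety with rational singularities.

Bondal--Orlov \cite[Section 5]{BO} predicted that there is a \emph{minimal} categorical resolution, meaning one that embeds fully faithfully into every other. Kuznetsov \cite[Conjecture 4.10]{Kuz08} conjectured that a strongly crepant categorical resolution, such as the derived category of a crepant resolution, is minimal. The minimal resolution is expected to be a categorical counterpart of intersection cohomology, see \cite{Pad}.

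\subsection{Non-existence of smallest resolutions}
Say that a categorical resolution is \emph{contained} in another one if it embeds by a fully faithful functor that commutes with $\pi^*$. We will show that Soergel's theorem does not lift to the categorification for any singular Schubert variety.
\begin{theorem*}[Theorem \ref{thm:schubert}]
Let $X_w$ be singular. There are categorical resolutions
$$\Db(\BS(\uw))=\cC_0,\ \cC_1,\ \cC_2,\ \dots$$
of $X_w$ which are $B$-equivariant, linear over $\cB$, and all categorify the bimodule $K_0^T(\BS(\uw))$. Every categorical resolution of $X_w$ is contained in only finitely many of them.
\end{theorem*}
The same construction applies to arbitrary singularities.
\begin{theorem*}[Theorem \ref{thm:general} and Corollary \ref{cor:smooth}]
A projective variety over $k$ has a categorical resolution which is contained in all others if and only if it is smooth.
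\end{theorem*}

\subsection{Crepant resolutions are not minimal}
One might try to save the conjecture by asking less of the embeddings or more of the resolutions. Our next result allows arbitrary embeddings, and its resolutions are birational and linear over $X$ itself.
\begin{theorem*}[Theorems \ref{thm:surface} and \ref{thm:toric}]
In each of the following two cases, $X$ is affine and has a crepant resolution $Y$. Moreover, $X$ has a categorical resolution $\cC$ such that no nonzero triangulated category with a strong generator embeds fully faithfully into both $\Db(Y)$ and $\cC$.
\begin{enumerate}
\item $X$ is the surface $xy=z^4$, and $\cC$ is the bounded derived category of a finite $\cO(X)$-algebra of finite global dimension.
\item $X$ is an isolated Gorenstein toric singularity of dimension $10$, and $\cC$ is a weakly crepant admissible subcategory of $\Db(Z)$, where $Z$ is the blow-up of $Y$ along a smooth subvariety.
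\end{enumerate}
\end{theorem*}
The first example is a desingularization in the original sense of \cite{BO}. In the second, both resolutions are pieces of the derived category of one ordinary resolution of $X$. Every smooth dg category has a strong generator, so each example disproves the conjectures of Bondal--Orlov and Kuznetsov on minimality. To our knowledge, no counterexample was known before.

\subsection{The method and earlier work}
All examples come from one operation. Given a resolution $\cC$ and an endofunctor $\Phi$ with $\Phi^2=0$ and $\pi_*\Phi=0$, we pass to modules over the monad $\id\oplus\Phi$. This gives another resolution with the same Grothendieck group, but in general with a different Euler form.

The operation itself is classical for rings, see \cite{FGR}, and closely related constructions of smooth dg algebras appear in \cite{Orl23}. In the toric example it amounts to adding one exceptional object and removing another. We took this idea from Kuznetsov's counterexample to the Jordan--H\"older property \cite{Kuz13}, which uses a quiver of Bondal. The new point is that the operation can be performed on the kernel of a resolution so as to exclude every candidate for a minimal one. For arbitrary varieties, we start from a resolution constructed by Efimov \cite{Efi}.

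\subsection{Further Directions}
Our results leave the following weaker forms of minimality open.
\subsubsection{Commutative resolutions}
We do not rule out a category that embeds into $\Db(Y)$ for all \emph{commutative} resolutions $Y\to X$, as suggested by the noncommutative minimal model program \cite{HL}. Nor do we address whether all crepant resolutions are derived equivalent. For Schubert varieties, a first question is whether the categories $\Db(\BS(\uw))$ for the various reduced expressions of $w$ have a canonical common piece.
\subsubsection{Reflexive modules}
The algebra in our surface example has torsion. We do not know whether a noncommutative crepant resolution embeds into every resolution of the form $\End(M)$ for a reflexive module $M$.

\subsection{Structure of the paper}
In Section \ref{sec:resolutions}, we fix our conventions on categorical resolutions.

In Section \ref{sec:bs}, we prove the local uniqueness statement for $K$-theory Soergel bimodules and study the kernel of the pushforward from a Bott--Samelson variety.

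In Section \ref{sec:surgery}, we introduce the operation on resolutions and prove the first two theorems.

In Section \ref{sec:crepant}, we treat crepant resolutions. This section is independent of Section \ref{sec:bs}.

\section{Preliminaries on categorical resolutions}\label{sec:resolutions}
In this section, we collect definitions and one general fact about admissible subcategories.

\subsection{Conventions}
Unless stated otherwise, a \emph{category} is an idempotent complete pretriangulated dg category over $k$, and all functors between derived categories are derived. We write $\Db(X)=\Db(\Coh(X))$ and $\Hom^\bullet(A,A')=\bigoplus_i\Hom(A,A'[i])$. The subcategory \emph{generated} by a set of objects is the smallest thick subcategory containing it.

A category is \emph{proper} if all spaces $\Hom^\bullet(A,A')$ are finite-dimensional. It is \emph{smooth} if it is the category $\Perf(\mathsf A)$ of perfect modules over a dg algebra $\mathsf A$ that is perfect as a bimodule over itself. The derived category of a smooth variety is smooth, and a smooth category has a strong generator, see \cite{Lun}. Semiorthogonal components of a smooth category are smooth, see \cite{LS}.

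A functor is a \emph{localization} if its image generates the target and it induces a fully faithful functor on the Verdier quotient by its kernel.

\subsection{Definition}
We follow \cite{Kuz08,KL}.
\begin{definition}\label{def:resolution}
A \emph{categorical resolution} of a variety $X$ is a smooth category $\cC$ with functors $\pi^*:\Perf(X)\to\cC$ and $\pi_*:\cC\to\Db(X)$ and an adjunction
$$\Hom(\pi^*P,A)\cong\Hom(P,\pi_*A)$$
whose unit $P\to\pi_*\pi^*P$ is an isomorphism. If $X$ is projective, we require $\cC$ to be proper.
\begin{enumerate}
\item It is \emph{localizing} if $\pi_*$ is a localization.
\item It is \emph{weakly crepant} if also $\Hom(A,\pi^*P)\cong\Hom(\pi_*A,P)$ naturally.
\item A categorical resolution $(\cM,\mu^*,\mu_*)$ is \emph{contained in} $\cC$ if there is a fully faithful exact $k$-linear functor $\epsilon:\cM\to\cC$ with $\epsilon\mu^*\cong\pi^*$.
\end{enumerate}
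\end{definition}
The definition in \cite{BO} asks for a localizing resolution, and all resolutions that we construct are localizing.

The kernel of $\pi_*$ is the right orthogonal of $\pi^*\Perf(X)$. So in (3), an object $A$ lies in $\ker\mu_*$ if and only if $\epsilon A$ lies in $\ker\pi_*$.

\subsection{Admissible subcategories}
Let $C$ be a commutative noetherian ring. A $C$-linear triangulated category is \emph{Ext-finite} if all modules $\Hom^\bullet(A,A')$ are finitely generated over $C$.
\begin{lemma}\label{lem:admissible}
A thick subcategory $\cM$ of an idempotent complete Ext-finite $C$-linear triangulated category is admissible if it has a strong generator.
\end{lemma}
\begin{proof}
The category $\cM$ is again $C$-linear, Ext-finite and idempotent complete. By \cite[Corollary 4.18]{Rou}, a $C$-linear cohomological functor $H$ on such a category with a strong generator is representable if $\bigoplus_iH(M[i])$ is finitely generated for all objects $M$. Applying this to $\cM$ and its opposite, we see that the restrictions of $\Hom(-,A)$ and $\Hom(A,-)$ to $\cM$ are representable for all $A$. Hence the inclusion has both adjoints.
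\end{proof}

\section{Preliminaries on Bott--Samelson resolutions}\label{sec:bs}
In this section, $\uw=(s_1,\dots,s_m)$ is a reduced expression of $w\in W$ and $p:Y=\BS(\uw)\to X_w$ is the Bott--Samelson resolution.

\subsection{Local uniqueness in $K$-theory}
The equivariant $K$-theory of a $T$-variety over $\cB$ is a module over $K_0^T(\cB)=R\otimes_{R^W}R$, and hence an $R$-bimodule. Let $\hat R$ be the completed local ring of $R$ at a prime ideal. The following adapts the usual argument for parity sheaves, see \cite{JMW}. It is not needed later and serves as a contrast to Theorem \ref{thm:schubert}.
\begin{proposition}\label{prop:local}
The bimodule $\hat R\otimes_RK_0^T(Y)$ has a unique indecomposable summand, up to isomorphism, whose restriction to the open Bruhat cell is nonzero. It does not depend on $\uw$, and it is a summand of $\hat R\otimes_RK_0^T(Y')$ for every $B$-equivariant resolution $Y'\to X_w$.
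\end{proposition}
\begin{proof}
Put $H=\hat R\otimes_RK_0^T(Y)$. For $y\in W$, let $\hat R_y$ be the bimodule $\hat R$ with right action twisted by $y$. Restriction to the open cell is a surjection $H\to\hat R_w$ whose kernel is filtered by bimodules $\hat R_y$ with $y\ne w$, see \cite[Section 4]{Ebe}. These have no nonzero maps to $\hat R_w$. So every endomorphism of $H$ induces a scalar on $\hat R_w$, which gives a ring homomorphism $\tau:\End(H)\to\hat R$.

Since $\End(H)$ is finite over the complete local ring $\hat R$, the Krull--Schmidt theorem holds for $H$. In a decomposition of $\id_H$ into primitive orthogonal idempotents, exactly one idempotent $e$ has $\tau(e)=1$. Its image $M$ is the required summand.

Choose a $B$-equivariant resolution dominating both $Y$ and $Y'$. Pullback and pushforward give bimodule maps $f:H\to\hat R\otimes_RK_0^T(Y')$ and $g$ in the opposite direction. All three resolutions are isomorphisms over the open cell, so $\tau(gf)=1$. Hence $egfe$ is a unit of the local ring $\End(M)$, and $M$ is a summand of $\hat R\otimes_RK_0^T(Y')$ with nonzero restriction to the open cell. Taking for $Y'$ another Bott--Samelson resolution shows that $M$ does not depend on $\uw$.
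\end{proof}

\subsection{The kernel of the pushforward}
Schubert varieties are normal and have rational singularities, see \cite[Chapter 3]{BK}. So $\Db(Y)$ is a categorical resolution of $X_w$.
\begin{lemma}\label{lem:kernel}
The functor $p_*:\Db(Y)\to\Db(X_w)$ is a localization. Its kernel is generated by a single object $U$, which can be chosen $B$-equivariant.
\end{lemma}
\begin{proof}
Put $Y_i=P_{s_1}\times_B\dots\times_BP_{s_i}\times_BX_{s_{i+1}\cdots s_m}$. Then $Y_0=X_w$, $Y_m=Y$, and $p$ is the composition of the multiplication maps $f:Y_i\to Y_{i-1}$. These satisfy $f_*\cO=\cO$.

\emph{Step 1:} We describe $f_*$, following \cite{VdB}; compare also \cite{BKS}. The variety $X_{s_i\cdots s_m}$ is stable under $P_{s_i}$. Hence $Y_i$ is a closed subvariety of a $\PP^1$-bundle over $Y_{i-1}$. The fundamental weight of $s_i$ gives an equivariant line bundle $\cL$ of degree one on the fibres of this bundle. The first higher direct image is right exact and vanishes for $\cL^{\pm1}$ on the $\PP^1$-bundle, so it also vanishes on $Y_i$. Thus $\cO\oplus\cL$ is a relative tilting bundle on $Y_i$. By \cite[Section 3]{VdB}, it induces an equivalence
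$$\Db(Y_i)\simeq\Db(\Coh(\cA)),\qquad\cA=f_*\mathcal{E}nd(\cO\oplus\cL).$$
Under this equivalence, $f_*$ is multiplication by the idempotent $e$ of the summand $\cO$, and $e\cA e=\cO_{Y_{i-1}}$. The algebra $\cA/\cA e\cA$ is a quotient of $(1-e)\cA(1-e)=\cO_{Y_{i-1}}$. So it equals $\cO_{Z_i}$ for a $B$-stable closed subscheme $Z_i\subset Y_{i-1}$.

Multiplication by $e$ is therefore a Serre quotient functor with kernel $\Coh(Z_i)$. A Serre quotient induces a Verdier quotient of bounded derived categories, see \cite{Miy}. Hence $f_*$ is a Verdier quotient functor whose kernel is generated by $\Coh(Z_i)$. The same reasoning applies to equivariant sheaves. In particular, every equivariant object on $Y_{i-1}$ lifts to an equivariant object on $Y_i$.

\emph{Step 2:} The category $\Db(Z)$ has an equivariant generator for every $B$-stable closed subscheme $Z\subset Y_{i-1}$. Indeed, we may assume that $Z$ is reduced. Finitely many powers of an equivariant very ample line bundle generate $\Perf(Z)$, see \cite[Theorem 4]{Orl09}. Together with the sheaves on the singular locus, they generate $\Db(Z)$. We conclude by noetherian induction.

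\emph{Step 3:} By Step 1, $p_*$ is a composition of Verdier quotient functors. Its kernel is generated by lifts to $Y$ of generators of the kernels of the individual functors $f_*$. By Steps 1 and 2, there are finitely many equivariant such lifts. Let $U$ be their direct sum.
\end{proof}

\section{Surgery on categorical resolutions}\label{sec:surgery}
In this section, we modify a categorical resolution along its kernel and deduce that singular projective varieties have no smallest resolution.

\subsection{Definition}
Let $\cC=\Perf(\mathsf A)$ be smooth. Let $\Phi$ be the endofunctor given by a cofibrant perfect $\mathsf A$-bimodule $\mathsf M$, and assume that $\Phi^2=0$. If $\cC$ is also proper, then every dg endofunctor is given by a perfect bimodule.
\begin{definition}
The \emph{surgery} $\cC[\Phi]$ is the category of pairs $(A,\theta)$ with $A\in\cC$ and $\theta:\Phi A\to A$. Its morphism complexes are
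\begin{equation}\label{eq:hom}
\RHom((A,\theta),(A',\theta'))=\fib\bigl(\RHom(A,A')\to\RHom(\Phi A,A')\bigr),
\end{equation}
where the map is $f\mapsto f\theta-\theta'\Phi(f)$.
\end{definition}
Equivalently, $\cC[\Phi]$ consists of those dg modules over the tensor algebra $\mathsf T=T_{\mathsf A}(\mathsf M)$ that are perfect over $\mathsf A$. Since $\Phi^2=0$, the algebra $\mathsf T$ is quasi-isomorphic to the square-zero extension $\mathsf A\oplus\mathsf M$.

The functor $\res:(A,\theta)\mapsto A$ has the left adjoint $\ind(A)=(A\oplus\Phi A,\theta)$, where $\theta$ is the inclusion of the second summand. So
\begin{equation}\label{eq:resind}
\res\circ\ind=\id\oplus\,\Phi.
\end{equation}
The fibre of the counit $\ind(A)\to(A,\theta)$ has underlying object $\Phi A$, which is killed by $\Phi$. Hence there is an exact triangle
\begin{equation}\label{eq:triangle}
\ind(\Phi A)\to\ind(A)\to(A,\theta).
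\end{equation}

\begin{proposition}\label{prop:surgery}
\begin{enumerate}
\item The category $\cC[\Phi]=\Perf(\mathsf T)$ is smooth. It is proper if $\cC$ is.
\item The functor $\ind$ induces an isomorphism $K_0(\cC)\cong K_0(\cC[\Phi])$.
\item Let $(\cC,\pi^*,\pi_*)$ be a localizing categorical resolution of $X$ with $\pi_*\Phi=0$. Then $\cC[\Phi]$, with the functors $\ind\circ\,\pi^*$ and $\pi_*\circ\res$, is a localizing categorical resolution of $X$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By \eqref{eq:resind}, perfect $\mathsf T$-modules are perfect over $\mathsf A$. The converse follows from \eqref{eq:triangle}. There is an exact sequence of bimodules
$$0\to\mathsf T\otimes_{\mathsf A}\mathsf M\otimes_{\mathsf A}\mathsf T\to\mathsf T\otimes_{\mathsf A}\mathsf T\to\mathsf T\to0.$$
Its first two terms are induced from the perfect $\mathsf A$-bimodules $\mathsf M$ and $\mathsf A$, so $\mathsf T$ is smooth. Properness follows from \eqref{eq:hom}.

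(2) The map is surjective by \eqref{eq:triangle}. It is injective because its composition with $\res$ is $1+[\Phi]$, and $[\Phi]^2=0$.

(3) The two functors are adjoint, and the unit is an isomorphism by \eqref{eq:resind} and $\pi_*\Phi=0$. Both $\ind$ and $\res$ preserve the kernels of the functors to $\Db(X)$. The unit of the adjunction between $\ind$ and $\res$ has cone $\Phi A$, and its counit has cone $\ind(\Phi A)[1]$. These cones lie in the kernels. So $\res$ induces an equivalence of the Verdier quotients by the kernels.
\end{proof}

\subsection{Enlarging all kernel objects}
The next statement is the main step. A suitable surgery leaves the kernel unchanged, but gives each of its nonzero objects many maps to one fixed perfect complex.
\begin{proposition}\label{prop:key}
Let $(\cC,\pi^*,\pi_*)$ be a localizing categorical resolution of a singular projective variety $X$. Let $\Phi$ be an endofunctor of $\cC$ and $P\in\Perf(X)$ such that
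\begin{enumerate}
\item[(a)] $\Phi(\cC)\subset\ker\pi_*$ and $\Phi(\ker\pi_*)=0$,
\item[(b)] $\Hom^\bullet(A,\Phi\pi^*P)\ne0$ for all nonzero $A\in\ker\pi_*$.
\end{enumerate}
Then the categories $\cC_n=\cC[\Phi^{\oplus n}]$ for $n\ge0$ are localizing categorical resolutions of $X$. Every categorical resolution of $X$ is contained in only finitely many of them.
\end{proposition}
\begin{proof}
By (a), we have $\Phi^2=0$, and Proposition \ref{prop:surgery} gives the first claim. Denote the functors of $\cC_n$ by $\pi_n^*$ and $\pi_{n*}$.

\emph{Step 1:} Let $(A,\theta)\in\ker\pi_{n*}$ be nonzero. Then $A$ is a nonzero object of $\ker\pi_*$, so $\Phi A=0$. By \eqref{eq:hom} and \eqref{eq:resind},
$$\Hom^\bullet((A,\theta),\pi_n^*P)=\Hom^\bullet(A,\pi^*P)\oplus\Hom^\bullet(A,\Phi\pi^*P)^{\oplus n}.$$
By (b), this space has dimension at least $n$.

\emph{Step 2:} Let $(\cM,\mu^*,\mu_*)$ be a categorical resolution that is contained in some $\cC_n$. We claim that $\ker\mu_*\neq0$.

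Regard $\cM$ as a subcategory of $\cC_n$. It is admissible by Lemma \ref{lem:admissible}. It contains $\pi_n^*\Perf(X)$, so $\cM^\perp\subset\ker\pi_{n*}$. Every $A\in\ker\pi_{n*}$ fits into a triangle $A'\to A\to A''$ with $A'\in\cM$ and $A''\in\cM^\perp$, and then $A'\in\ker\mu_*$.

If $\ker\mu_*=0$, it follows that $\ker\pi_{n*}=\cM^\perp$. Then $\cM\simeq\cC_n/\ker\pi_{n*}$ is a full subcategory of $\Db(X)$ that generates it, and so $\Db(X)$ is proper. This is impossible, because $\Hom^\bullet(\cO_x,\cO_x)$ is infinite-dimensional at a singular point $x$.

\emph{Step 3:} Fix a nonzero $A\in\ker\mu_*$. If $\epsilon:\cM\to\cC_n$ is an embedding as in Definition \ref{def:resolution}(3), then $\epsilon A$ is a nonzero object of $\ker\pi_{n*}$. By Step 1,
$$n\le\dim\Hom^\bullet(\epsilon A,\pi_n^*P)=\dim\Hom^\bullet(A,\mu^*P).$$
The right hand side is finite and does not depend on $n$.
\end{proof}

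\subsection{Schubert varieties}
We return to $Y=\BS(\uw)$. Denote by $\iota:X_w\to\cB$ the inclusion and put $q=\iota p$. Let $U$ be the equivariant generator from Lemma \ref{lem:kernel}, and define
$$\Phi(A)=U\otimes q^*q_*A.$$
This functor preserves $\Db(Y)$ because $Y$ and $\cB$ are smooth. It is given by the equivariant kernel $U\boxtimes\cO$ on the derived fibre product $Y\times^{\mathbb L}_{\cB}Y$, so it is a morphism in the categorification proposed in \cite{Ebe}.

The functor $\Phi$ is linear over $\Perf(\cB)$ and vanishes over the open Bruhat cell. Hence $\cC_n=\Db(Y)[\Phi^{\oplus n}]$ is linear over $\Perf(\cB)$ and agrees with $\Db(Y)$ over the open cell. Let $\cC_n^B$ be its equivariant version, the category of pairs $(A,\theta)$ in $\Db(\Coh_B(Y))$.
\begin{theorem}\label{thm:schubert}
Assume that $X_w$ is singular.
\begin{enumerate}
\item Each $\cC_n$ is a localizing categorical resolution of $X_w$.
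\item There are isomorphisms of $R$-bimodules
$$K_0(\cC_n^B)\cong K_0^T(Y)\cong R\otimes_{R^{s_1}}\dots\otimes_{R^{s_m}}R.$$
\item Every categorical resolution of $X_w$ is contained in only finitely many $\cC_n$.
\end{enumerate}
\end{theorem}
\begin{proof}
We check the assumptions of Proposition \ref{prop:key}. We have $\ker p_*=\ker q_*$. So $\Phi$ kills $\ker p_*$, and $q_*\Phi(A)=q_*U\otimes q_*A=0$ by the projection formula. This is (a).

For (b), let $\cO(1)$ be very ample on $\cB$ and put $P=\bigoplus_{i=0}^{\dim\cB}\cO_{X_w}(i)$. Let $A\in\ker p_*$ be nonzero and put $\mathcal H=q_*(A^\vee\otimes U)$. Since $U$ generates the kernel, $\Hom^\bullet(A,U)\neq0$. So $\mathcal H$ is a nonzero perfect complex on $\cB$ supported in $X_w$, and therefore $\mathcal H\otimes\iota_*\cO_{X_w}\ne0$. By the projection formula,
$$\Hom^\bullet(A,\Phi p^*P)=\bigoplus_{i=0}^{\dim\cB}H^\bullet(\cB,\mathcal H\otimes\iota_*\cO_{X_w}\otimes\cO(i)).$$
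This is nonzero, because the line bundles $\cO(-i)$ for $0\le i\le\dim\cB$ generate $\Db(\cB)$, see \cite[Theorem 4]{Orl09}. We obtain (1) and (3).

The proof of Proposition \ref{prop:surgery}(2) uses only \eqref{eq:resind} and \eqref{eq:triangle}, so it applies to $\cC_n^B$. The resulting isomorphism is linear over $K_0^B(\cB)=R\otimes_{R^W}R$. This gives (2).
\end{proof}
In particular, one $K$-theory Soergel bimodule is categorified by infinitely many inequivalent resolutions of $X_w$.

\subsection{Arbitrary projective varieties}
We use the following theorem of Efimov \cite[Theorem 1.8]{Efi}. For every separated scheme $X$ of finite type over $k$, there is a smooth projective variety $X'$ and a localization $\pi_*:\Db(X')\to\Db(X)$ whose kernel is generated by a single object.
\begin{theorem}\label{thm:general}
Let $X$ be a singular projective variety. There are localizing categorical resolutions $\cC_0,\cC_1,\dots$ of $X$ with isomorphic Grothendieck groups, such that every categorical resolution of $X$ is contained in only finitely many of them.
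\end{theorem}
\begin{proof}
Let $\pi_*:\cC=\Db(X')\to\Db(X)$ be as in Efimov's theorem, and let $U$ generate its kernel. For $P\in\Perf(X)$, the functor $\RHom(P,\pi_*-)$ has finite-dimensional total cohomology. Since $\cC$ is smooth and proper, it is represented by an object $\pi^*P$.

This object is left orthogonal to $\ker\pi_*$. Hence
$$\Hom(\pi_*\pi^*P,\pi_*A)=\Hom(\pi^*P,A)=\Hom(P,\pi_*A)$$
for all $A\in\cC$. The objects $\pi_*A$ generate $\Db(X)$, so the unit is an isomorphism. Thus $\cC$ is a localizing categorical resolution.

Put $\Phi(A)=U\otimes_kR\Gamma(X,\pi_*A)$ and $P=\cO_X$. Condition (a) of Proposition \ref{prop:key} is clear. Condition (b) holds because $U$ generates the kernel and is a direct summand of $\Phi\pi^*\cO_X$.
\end{proof}
\begin{corollary}\label{cor:smooth}
A projective variety $X$ has a categorical resolution that is contained in all others if and only if it is smooth.
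\end{corollary}
\begin{proof}
If $X$ is smooth, then $\pi^*$ embeds $\Db(X)$ into every categorical resolution. Otherwise apply Theorem \ref{thm:general}.
\end{proof}
\begin{remark}
The category $\cC[\Phi]$ is a full subcategory of the gluing of two copies of $\cC$ along $\id\oplus\Phi$. By Orlov's gluing theorem \cite{Orl16}, the resolutions $\cC_n$ in Theorems \ref{thm:schubert} and \ref{thm:general} are therefore admissible subcategories of derived categories of smooth projective varieties.
\end{remark}

\section{Crepant resolutions and Euler forms}\label{sec:crepant}
In this section, we show that crepant resolutions need not be minimal. Throughout, $X$ is an affine variety and $p:Y\to X$ is a projective resolution. We assume that $Y$ has even dimension, trivial canonical bundle and a Grothendieck group $K_0(Y)$ of finite rank.

\subsection{An obstruction to embeddings}
Let $\cC$ be an Ext-finite $\cO(X)$-linear category. We call $A\in\cC$ \emph{finite} if $\Hom^\bullet(A,A)$ is finite-dimensional over $k$. Equivalently, $\id_A$ is killed by an ideal of finite codimension. The finite objects form a triangulated subcategory $\cC_{\mathrm{fin}}$. The \emph{Euler form}
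$$\chi(A,A')=\sum_i(-1)^i\dim\Hom(A,A'[i])$$
is defined whenever one of the two objects is finite.

On $Y$, Grothendieck duality identifies $\RHom(A',A)$ with the dual of $\RHom(A,A')$ with respect to a dualizing complex of $X$. This has two consequences. First, $\Hom^\bullet(A,A')=0$ if and only if $\Hom^\bullet(A',A)=0$. Second, the Euler form on $\Db(Y)$ is symmetric, since $\dim Y$ is even.

\begin{proposition}\label{prop:obstruction}
Let $U,V\in\Db(Y)$ be finite objects with
$$\chi(U,V)=0\quad\text{and}\quad\chi(U,U)\chi(V,V)\ne0.$$
Let $\cC$ be an Ext-finite $\cO(X)$-linear category and $I:\Db(Y)\to\cC$ an $\cO(X)$-linear functor that induces surjections
$$K_0(Y)\to K_0(\cC)\quad\text{and}\quad K_0(\Db(Y)_{\mathrm{fin}})\to K_0(\cC_{\mathrm{fin}}).$$
Assume that, whenever $A$ or $A'$ is finite,
\begin{equation}\label{eq:euler}
\chi(IA,IA')=\chi(A,A')+\chi(A,U)\chi(V,A').
\end{equation}
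Then no nonzero triangulated category with a strong generator has fully faithful exact $k$-linear functors to both $\Db(Y)$ and $\cC$.
\end{proposition}
\begin{proof}
Suppose that $\cM$ is such a category. We may assume that it is idempotent complete.

\emph{Step 1:} We show that $\cM\to\Db(Y)$ is an equivalence, by the argument of \cite[Example 3.2]{Bri}. Its image is admissible by Lemma \ref{lem:admissible}. By duality, $\cM$ and $\cM^\perp$ are orthogonal in both directions, so $\Db(Y)=\cM\oplus\cM^\perp$.

The indecomposable objects $\cO_Y$ and $\cO_y$ for $y\in Y$ each lie in one of the two summands. They all lie in the same one, because $\Hom(\cO_Y,\cO_y)\neq0$. The other summand is orthogonal to all $\cO_y$ and hence zero. As $\cM\ne0$, we get $\cM\simeq\Db(Y)$.

\emph{Step 2:} It remains to rule out a fully faithful functor $\epsilon:\Db(Y)\to\cC$. Let $N$ be the quotient of $K_0(\Db(Y)_{\mathrm{fin}})\otimes\Q$ by the classes that pair to zero with all of $K_0(Y)$. It is finite-dimensional. The Euler form of $Y$ is symmetric, so the right hand side of \eqref{eq:euler} defines a bilinear form $\chi'$ on $N$. This form is not symmetric:
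$$\chi'(U,V)=\chi(U,U)\chi(V,V)\neq0,\qquad\chi'(V,U)=0.$$

Choose finite objects $A_1,\dots,A_r$ whose classes form a basis of $N$. The objects $\epsilon A_j$ are finite, since $\epsilon$ is fully faithful. So $[\epsilon A_j]=I(a_j)$ for some $a_j\in K_0(\Db(Y)_{\mathrm{fin}})$.

Suppose that $\sum c_ja_j=0$ in $N$. By \eqref{eq:euler} and the surjectivity of $K_0(Y)\to K_0(\cC)$, the class $\sum c_j[\epsilon A_j]$ pairs to zero with all of $K_0(\cC)$. Pairing it with $\epsilon A$ gives $\sum c_j\chi(A,A_j)=0$ for all $A\in\Db(Y)$. Hence all $c_j$ vanish, and the $a_j$ form a basis of $N$. In this basis,
$$\chi'(a_i,a_j)=\chi(\epsilon A_i,\epsilon A_j)=\chi(A_i,A_j)$$
is symmetric. This is a contradiction.
\end{proof}

\subsection{A surface singularity}
Let $\mu_4$ act on $k[u,v]$ with weights $1$ and $-1$, and let
$$X=\Spec k[u,v]^{\mu_4}=\{xy=z^4\}.$$
Let $Y$ be the minimal resolution and $\Lambda=k[u,v]\rtimes\mu_4$. The McKay correspondence \cite{KV} is an $\cO(X)$-linear equivalence $\Db(Y)\simeq\Db(\Lambda)$. Under it, $p_*$ is multiplication by the idempotent $e$ of the trivial character, and $e\Lambda e=\cO(X)$. The group $K_0(Y)$ has rank $4$.

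For $j\in\mathbb Z/4$, let $S_j$ be the one-dimensional $\Lambda$-module at the origin on which $\mu_4$ acts with weight $j$. The Koszul resolution of $S_j$ involves only the weights $j$ and $j\pm1$. It gives
\begin{equation}\label{eq:simples}
\Hom^\bullet(S_j,S_j)=k\oplus k[-2]\quad\text{and}\quad\Hom^\bullet(S_1,S_3)=0.
\end{equation}
Consider the one-dimensional bimodule $M=S_1\otimes_kS_3^*$ and the square-zero extension
$$\Lambda'=\Lambda\oplus M.$$
The ring $\cO(X)$ acts on both sides of $M$ through its residue field at the origin. So $\Lambda'$ is a finite $\cO(X)$-algebra that agrees with $\Lambda$ away from the origin, and $e\Lambda'e=\cO(X)$.

\begin{theorem}\label{thm:surface}
The algebra $\Lambda'$ has finite global dimension, and $\Db(\Lambda')$ is a localizing categorical resolution of $X$. No nonzero triangulated category with a strong generator embeds fully faithfully into both $\Db(Y)$ and $\Db(\Lambda')$.
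\end{theorem}
\begin{proof}
The algebra $\Lambda$ is smooth, and the finite-dimensional bimodule $M$ is perfect. The associated functor is
$$\Phi(A)=M\otimes^{\mathbb L}_\Lambda A=S_1\otimes_k\RHom(A,S_3)^*.$$
We have $\Phi^2=0$ by \eqref{eq:simples}, and $p_*\Phi=0$ because $eS_1=0$. So the derived tensor algebra of $M$ is $\Lambda'$, and $\Db(\Lambda)[\Phi]=\Db(\Lambda')$. Multiplication by $e$ is a Serre quotient functor, so $\Db(\Lambda)$ is localizing. By Proposition \ref{prop:surgery}, $\Db(\Lambda')$ is a localizing categorical resolution. The algebra $\Lambda'$ is smooth and hence has finite global dimension.

We apply Proposition \ref{prop:obstruction} with $I=\ind$, $U=S_1$ and $V=S_3$. The conditions on $U$ and $V$ follow from \eqref{eq:simples}, and both surjections follow from \eqref{eq:triangle}. By \eqref{eq:resind},
$$\chi(\ind A,\ind A')=\chi(A,A')+\chi(A,\Phi A')=\chi(A,A')+\chi(A,S_1)\chi(A',S_3).$$
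This is \eqref{eq:euler}, by the symmetry of $\chi$.
\end{proof}

\subsection{A toric singularity}
We now carry out a surgery inside the derived category of a blow-up. Let
$$S=\PP^4\times\PP^3,\qquad\cN=\cO(-1,-2)\oplus\cO(-2,-1)^{\oplus2}.$$
Let $Y$ be the total space of $\cN$, with zero section $i:S\to Y$. It has dimension $10$, and its canonical bundle is trivial since $\det\cN=\omega_S$. Moreover, $K_0(Y)=K_0(S)$ has finite rank.

The bundle $\cN^\vee$ is ample. So $p:Y\to X=\Spec H^0(Y,\cO_Y)$ is a projective crepant resolution of an isolated Gorenstein toric singularity, which contracts $S$ to the singular point.

The bundle $\cT=\bigoplus\cO_Y(a,b)$, where $0\le a\le4$ and $0\le b\le3$, generates $\Db(Y)$. It has no higher self-extensions, because $\Sym\cN^\vee$ is a sum of line bundles of non-negative bidegree. So $\cT$ is a tilting bundle with summand $\cO_Y$, and $p_*$ is multiplication by an idempotent of $\End(\cT)$. As before, $\Db(Y)$ is a localizing categorical resolution of $X$.

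Write
$$i_*\cN=U\oplus V,\qquad U=i_*\cO(-1,-2),\qquad V=i_*\cO(-2,-1)^{\oplus2}.$$
\begin{lemma}\label{lem:orthogonal}
We have $p_*U=p_*V=0$, $\Hom^\bullet(V,U)=0$, $\chi(U,U)=2$ and $\chi(V,V)=8$.
\end{lemma}
\begin{proof}
A line bundle $\cO(a,b)$ on $S$ is acyclic if $-4\le a\le-1$ or $-3\le b\le-1$. This gives the first claim. For line bundles $\cL,\cL'$ on $S$, the Koszul resolution gives
$$\Hom^\bullet(i_*\cL,i_*\cL')=\bigoplus_{j=0}^3H^\bullet(S,\cL^{-1}\otimes\cL'\otimes{\textstyle\bigwedge^j}\cN)[-j].$$
The line bundles occurring in the exterior powers of $\cN$ have bidegrees
$$(0,0),\ (-1,-2),\ (-2,-1),\ (-3,-3),\ (-4,-2),\ (-5,-4).$$
Only the first and the last have cohomology. So $\Hom^\bullet(i_*\cL,i_*\cL)=k\oplus k[-10]$, which gives the two Euler characteristics. For $\Hom^\bullet(V,U)$ we twist by $\cO(1,-1)$ and obtain the bidegrees
$$(1,-1),\ (0,-3),\ (-1,-2),\ (-2,-4),\ (-3,-3),\ (-4,-5).$$
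All of these line bundles are acyclic.
\end{proof}

Let $\sigma:Z\to Y$ be the blow-up along $S$ and put $\pi=p\sigma$. The exceptional divisor $j:D\to Z$ is the $\PP^2$-bundle $h:D\to S$ of lines in $\cN$. Its normal bundle is $\cO_D(-1)$, and $h_*\cO_D(1)=\cN^\vee$. Define
$$E=j_*(h^*\omega_S^{-1}\otimes\cO_D(-2))[2].$$
\begin{lemma}\label{lem:E}
The object $E$ is exceptional and $\sigma_*E=0$. For $A\in\Db(Y)$, there is a natural isomorphism
$$\Hom^\bullet(E,\sigma^*A)\cong\Hom^\bullet(U\oplus V,A).$$
\end{lemma}
\begin{proof}
The first two claims follow from $H^\bullet(D,\cO_D)=k$ and $h_*\cO_D(-1)=h_*\cO_D(-2)=0$. For the last, we use $j^!=\cO_D(-1)[-1]\otimes j^*$ and $i^!=\omega_S[-3]\otimes i^*$:
\begin{align*}
\Hom^\bullet(E,\sigma^*A)&\cong\Hom^\bullet_D(h^*\omega_S^{-1},h^*i^*A\otimes\cO_D(1)[-3])\\
&\cong\Hom^\bullet_S(\cN,\omega_S\otimes i^*A[-3])\\
&\cong\Hom^\bullet_Y(i_*\cN,A).\qedhere
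\end{align*}
\end{proof}
The projection $U\oplus V\to U$ corresponds to a morphism $E\to\sigma^*U$. Complete it to an exact triangle
\begin{equation}\label{eq:F}
E\to\sigma^*U\to F.
\end{equation}
By Lemma \ref{lem:E}, for all $A\in\Db(Y)$,
\begin{equation}\label{eq:homF}
\Hom^\bullet(\sigma^*A,F)=\Hom^\bullet(A,U),\qquad\Hom^\bullet(F,\sigma^*A)=\Hom^\bullet(V,A)[-1].
\end{equation}
In particular, $\Hom^\bullet(F,\sigma^*U)=0$ by Lemma \ref{lem:orthogonal}. Since also $\Hom^\bullet(\sigma^*U,E)=0$, the triangle \eqref{eq:F} gives
$$\Hom^\bullet(F,F)=\Hom^\bullet(F,E[1])=\Hom^\bullet(E[1],E[1])=k.$$
So $F$ is exceptional. We now add $E$ to the crepant resolution and remove $F$:
$$\cD=\langle E,\sigma^*\Db(Y)\rangle\subset\Db(Z),\qquad\cC=\{A\in\cD\mid\Hom^\bullet(A,F)=0\}.$$

\begin{theorem}\label{thm:toric}
The category $\cC$ is an admissible subcategory of $\Db(Z)$. With the restrictions of $\pi^*$ and $\pi_*$, it is a localizing and weakly crepant categorical resolution of $X$. No nonzero triangulated category with a strong generator embeds fully faithfully into both $\Db(Y)$ and $\cC$.
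\end{theorem}
\begin{proof}
\emph{Step 1:} We show that $\cC$ is a resolution with the stated properties. The objects $E$ and $F$ are exceptional and have proper support. So $\cD$ is admissible in $\Db(Z)$, and $\cD=\langle F,\cC\rangle$ is a semiorthogonal decomposition. Hence $\cC$ is smooth, and it is admissible by Lemma \ref{lem:admissible}.

By Lemmas \ref{lem:orthogonal} and \ref{lem:E}, we have $\pi_*E=\pi_*F=0$. So $\cC$ contains $\pi^*\Perf(X)$ and is a categorical resolution. It is localizing, because
$$\cC/\ker\pi_*\simeq\cD/\ker\pi_*\simeq\Db(Y)/\ker p_*\simeq\Db(X).$$

For $P\in\Perf(X)$ and $A\in\cD$, consider the map $\Hom^\bullet(A,\pi^*P)\to\Hom^\bullet(\pi_*A,P)$ induced by $\pi_*$. It is bijective for $A\in\sigma^*\Db(Y)$, since $p$ is crepant. For $A=E$, the target vanishes. So does the source, which is
$$\Hom^\bullet(U\oplus V,p^*P)=\Hom^\bullet(p_*(U\oplus V),P)=0.$$
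Hence the map is bijective on all of $\cD$, and $\cC$ is weakly crepant.

\emph{Step 2:} We apply Proposition \ref{prop:obstruction}. The conditions on $U$ and $V$ hold by Lemma \ref{lem:orthogonal}. Let $\rho:\cD\to\cC$ be right adjoint to the inclusion. It fits into exact triangles
\begin{equation}\label{eq:rho}
\rho A\to A\to\RHom(A,F)^*\otimes_kF.
\end{equation}
Put $I=\rho\sigma^*$. Every $A\in\cC$ is an extension of $\sigma^*\sigma_*A$ and a finite sum of shifts of $E$, and $\sigma_*A$ is finite if $A$ is. Moreover, $\rho A=A$, and $\rho E\cong IU$ by \eqref{eq:F}. This gives the two required surjections.

Finally, let $A,A'\in\Db(Y)$, one of them finite. Adjunction, \eqref{eq:rho} and \eqref{eq:homF} give
\begin{align*}
\chi(IA,IA')&=\chi(\rho\sigma^*A,\sigma^*A')\\
&=\chi(A,A')-\chi(\sigma^*A,F)\chi(F,\sigma^*A')\\
&=\chi(A,A')+\chi(A,U)\chi(V,A').
\end{align*}
This is \eqref{eq:euler}.
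\end{proof}

\begin{remark}
The functor $I$ induces an isomorphism $K_0(Y)\cong K_0(\cC)$, since $K_0(\cD)=K_0(Y)\oplus\mathbb Z[E]$ and $[F]=[\sigma^*U]-[E]$. So, as in Theorem \ref{thm:schubert}, the Grothendieck group does not distinguish the resolutions. Here they are distinguished by the Euler form on it.
\end{remark}

\end{document}
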